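\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\G}{\Gamma}
\newcommand{\q}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\title{Bounded algebraic closure \& an infinitary Tarski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every $k$ there is $N$ with the following property. Suppose that the $N$-generated subgroups of a group $G$ are free, proper, and satisfy the ascending chain condition. Then $G$ agrees with the free group $F_\omega$ on all sentences of quantifier rank at most $k$, even when infinite conjunctions are allowed. This gives a Tarski theorem for free groups of large rank in a language which expresses subgroup membership, and an algebraic characterization of the groups which agree with $F_\omega$ at every finite quantifier rank.

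It follows that the theories of closed hyperbolic manifold groups converge to the theory of free groups as the injectivity radius grows, uniformly in the dimension and over all sentences of a given quantifier rank. The same holds for one-relator groups as the primitivity rank grows. We also bound the degree of an algebraic element of a free group in terms of the number of parameters and the quantifier rank of a formula witnessing algebraicity.
\end{abstract}

\section{Introduction}

In field theory, two algebraically closed fields of the same characteristic are compared by extending isomorphisms between subfields one element at a time. A new element is either algebraic, and then it has a counterpart in the algebraic closure on the other side, or transcendental, and then any transcendental element will do. The Lefschetz principle adds that a sentence true in characteristic zero is true in every large characteristic. Our purpose is to carry out this argument for free groups.

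Free groups have two notions of algebraic closure. The model-theoretic closure $acl(A)$ is the union of the finite sets definable over $A$. Ould Houcine and Vallino \cite{OV} identified it with a vertex group of a JSJ-decomposition, and showed that it is finitely generated and compressed. The second notion goes back to Takahasi \cite{Tak} and was developed in \cite{MVW}: an extension $K\leq E$ of free groups is \emph{algebraic} if no proper free factor of $E$ contains $K$. We shall see that, in large rank, the algebraic extensions of \emph{bounded rank} determine types up to any given quantifier rank.

Tarski's problem was solved by Sela \cite{Sel} and by Kharlampovich and Myasnikov \cite{KM}: all nonabelian free groups are elementarily equivalent. Both solutions analyze the systems of equations which occur in a given sentence. Convergence to the theory of free groups has since been studied for random groups, by the same tools and one sentence at a time; see \cite{KS}.

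Our method does not look at equations, and it applies to \emph{infinitary} formulas, in which arbitrary conjunctions and disjunctions are allowed. Every isomorphism-invariant property of a marked group $\q{x_1,\dots,x_n}$ is then quantifier-free. Examples are ``$x_1\in\q{x_2,\dots,x_n}$'', ``$\q{x_1,\dots,x_n}$ has rank three'' and ``$x_1$ is primitive in $\q{x_1,\dots,x_n}$''. This language is far from tame, since the relation $x\in\q y$ already defines divisibility on centralizers, and hence arithmetic. It also separates all the groups $F_n$, because being $n$-generated is a sentence of quantifier rank $n+1$.

Throughout, \emph{$n$-generated} means generated by at most $n$ elements.

\begin{defn}
A group is \emph{strongly $N$-free} if its $N$-generated subgroups are free and, for each $n\leq N$, every $n$-generated subgroup is contained in a maximal $n$-generated subgroup.
\end{defn}

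The second condition follows from the ascending chain condition on $N$-generated subgroups. Thus it holds in free groups \cite{Tak}. Here is our main result.

\begin{thm}\label{main}
For every $k$ there is $N$ such that all strongly $N$-free groups which are not $N$-generated satisfy the same infinitary sentences of quantifier rank at most $k$. In particular this applies to all free groups of rank greater than $N$. One can bound $N$ by a tower of exponentials of height $O(k)$.
\end{thm}

The maximality condition cannot be dropped, even for first-order sentences. Indeed, $\mathbb Z[1/2]*F_\omega$ is locally free and has a centralizer consisting of squares. Moreover, the hypotheses are exactly the right ones in the limit.

\begin{thm}\label{char}
A group satisfies the same infinitary sentences of finite quantifier rank as $F_\omega$ if and only if it is locally free, it is not finitely generated, and for every $n$ each $n$-generated subgroup lies in a maximal one.
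\end{thm}

Many groups which are far from free are strongly $N$-free, so we obtain a Lefschetz principle in negative curvature. Recall that the \emph{primitivity rank} $\pi(w)$ of an element $w$ of a free group is the least rank of a subgroup containing $w$ as a nonprimitive element \cite{Pud}.

\begin{thm}\label{geom}
For every $k$ there is $R$ such that each of the following groups satisfies the same infinitary sentences of quantifier rank at most $k$ as $F_\omega$, and hence the same first-order sentences of quantifier rank at most $k$ as $F_2$.

$(1)$ The fundamental group of a closed manifold of any dimension $\geq2$, with sectional curvature $\leq-1$ and injectivity radius $\geq R$.

$(2)$ A one-relator group $F_n/\langle\!\langle w\rangle\!\rangle$ with $R\leq\pi(w)<\infty$.

$(3)$ Any nonfree group acting properly and cocompactly on a proper geodesic $\delta$-hyperbolic space $X$, where $\delta>0$, with $d(x,gx)\geq R\delta$ for all $x\in X$ and $g\neq1$.
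\end{thm}

Case $(3)$ covers almost all terms of a descending chain of finite-index normal subgroups with trivial intersection, in any hyperbolic group which is not virtually free. Taking a cocompact lattice in $Sp(2,1)$, we see that no family of sentences of bounded quantifier rank true in $F_\omega$ can exclude property (T).

Finally we return to $acl(A)$. When $A$ has two generators, its algebraic closure can have arbitrarily large rank. The part reached with a given quantifier rank is nevertheless uniformly bounded, and so is the corresponding Galois group.

\begin{thm}\label{galois}
For all $k,n$ there is $b$ with the following property. Let $F$ be a free group of any finite rank and $A$ an $n$-generated nonabelian subgroup. Then $acl(A)$ has an $Aut(F/A)$-invariant subgroup $H$ of rank at most $b$ which contains every finite set definable over $A$ by a first-order formula of quantifier rank at most $k$. The group $Aut(F/A)$ acts on $H$ through a group of order at most $3^{b^2}$.
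\end{thm}

The only deep input to Theorems \ref{main} and \ref{char} is the work of Jaikin-Zapirain \cite{JZ} on compressed subgroups. We use neither Makanin--Razborov diagrams nor the shortening argument. In particular we get a short proof that every first-order sentence has the same truth value in $F_n$ for all large $n$. The argument does not reprove $F_2\equiv F_3$, and we quote \cite{Sel,KM} to pass from $F_\omega$ to $F_2$ in Theorem \ref{geom}. The general plan, a bounded closure followed by a generic extension, is borrowed from the zero-one law of Shelah and Spencer for sparse random graphs \cite{SS}.

Section 2 collects the background. In Section 3 we show that the algebraic extensions of bounded rank of a subgroup all lie in one subgroup of bounded rank. Section 4 contains the back-and-forth argument and the proofs of Theorems \ref{main} and \ref{char}. Theorems \ref{geom} and \ref{galois} are proved in Section 5.

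\section{Prerequisites}

\subsection{Model theory}

An \emph{infinitary formula} is a formula of $\mathcal L_{\infty\omega}$ in the language of groups. It has finitely many free variables, and is built from equations by negation, quantification over one variable, and conjunctions and disjunctions of arbitrary sets of formulas. Its \emph{quantifier rank} is the depth of nesting of quantifiers. The lengths of the words occurring in it play no role.

For tuples $\bar a\in G^n$ and $\bar a'\in G'^n$, we write $\bar a\equiv_k\bar a'$ if they satisfy the same infinitary formulas of quantifier rank at most $k$. The following is the usual back-and-forth criterion, proved by induction on formulas.

\begin{lem}\label{bf}
$(1)$ If $\bar a\mapsto\bar a'$ extends to an isomorphism $\q{\bar a}\to\q{\bar a'}$, then $\bar a\equiv_0\bar a'$.

$(2)$ Suppose that for each $y\in G$ there is $y'\in G'$ with $(\bar a,y)\equiv_k(\bar a',y')$, and conversely. Then $\bar a\equiv_{k+1}\bar a'$. \qed
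\end{lem}

\subsection{Algebraic extensions, closed subgroups \& Stallings graphs}

We write $\rk H$ for the least number of generators of $H$. An \emph{algebraic extension of $K$ in $G$} is a finitely generated free subgroup $E\geq K$ of $G$ in which $K$ lies in no proper free factor. The trivial group has no proper algebraic extension. The next facts are standard \cite{MVW}.

\begin{lem}\label{alg}
Let $K,E,L$ be finitely generated subgroups of a free group $\Phi$.

$(1)$ If $K\leq E$ is algebraic, then every free factor of $\Phi$ containing $K$ contains $E$.

$(2)$ Being an algebraic extension is transitive. If $K\leq E$ is algebraic and $K\leq L$, then $L\leq\q{E,L}$ is algebraic. Hence a join of finitely many algebraic extensions of $K$ is algebraic.

$(3)$ If $K\leq E$, then $E=E_0*E_1$ with $E_0$ algebraic over $K$.
\end{lem}

\begin{proof}
By Kurosh's theorem, a free factor of $\Phi$ meets $E$ in a free factor of $E$. This gives $(1)$, and $(2)$ follows from $(1)$. For $(3)$, take a free factor of least rank containing $K$.
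\end{proof}

\begin{defn}
A finitely generated subgroup $K$ of $G$ is \emph{closed} if every finitely generated subgroup of $G$ properly containing $K$ has rank greater than $\rk K$.

A subgroup $L\geq K$ is an \emph{$s$-hull} of $K$ in $G$ if it contains every algebraic extension of $K$ in $G$ of rank at most $s$.
\end{defn}

\begin{lem}\label{closure}
Let $G$ be strongly $N$-free.

$(1)$ If $n\leq N$, every $n$-generated subgroup has a closed algebraic extension of rank at most $n$.

$(2)$ If $K$ is closed, $\rk K<N$ and $g\notin K$, then $\q{K,g}=K*\q g$, with $g$ of infinite order.
\end{lem}

\begin{proof}
$(1)$ Let $m$ be the least rank of a subgroup containing the given subgroup $K$, and let $H$ be a maximal $m$-generated subgroup containing $K$. Then $H$ is closed. It is algebraic over $K$ because a proper free factor has smaller rank.

$(2)$ The group $\q{K,g}$ is free of rank $\rk K+1$. Since free groups of finite rank are Hopfian, $K*\mathbb Z\to\q{K,g}$ is an isomorphism.
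\end{proof}

Let $\Phi$ be a free group of finite rank, and let $\mathcal D$ be the Linnell division ring containing $\mathbb Q[\Phi]$. For $H\leq\Phi$, let $I_H$ be the left ideal of $\mathbb Q[\Phi]$ generated by the elements $h-1$, $h\in H$. It is a free module of rank $\rk H$, and $\mathbb Q[\Phi]/I_H=\mathbb Q[\Phi/H]$. Tensor products below are taken over $\mathbb Q[\Phi]$. A subgroup is \emph{compressed} if it lies in no subgroup of smaller rank. Closed subgroups are called strictly compressed in \cite{JZ}.

\begin{thm}[{\cite[Corollaries 1.2, 1.4 and 1.5]{JZ}}]\label{jz}
Let $K\leq\Phi$ be finitely generated.

$(1)$ If $K$ is compressed, then $\mathcal D\otimes I_K\to\mathcal D\otimes I_\Phi$ is injective, and $\rk(K\cap L)\leq\rk L$ for every finitely generated $L\leq\Phi$.

$(2)$ If $K$ is closed in $\Phi$, then $I_\Phi/I_K\to\mathcal D\otimes(I_\Phi/I_K)$ is injective.

$(3)$ Among the subgroups of least rank containing $K$ there is a greatest one. \qed
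\end{thm}

Fix a basis of $\Phi$, with Cayley tree $T$. For a finitely generated $H\neq1$, let $T_H$ be the convex hull of the orbit $H\cdot1$, and let $\G_H=H\backslash T_H$ be the based Stallings graph. A vertex of $\G_H$ is \emph{marked} if it is the base vertex or has valence at least three. All other vertices have valence two, so the marked vertices cut $\G_H$ into \emph{arcs}. Counting the Euler characteristic shows that there are at most $3\rk H-1$ arcs and at most $2\rk H$ marked vertices.

\section{Boundedness of algebraic extensions}

Put $c(e)=\prod_{j=1}^e(1+3j)$, so that $c(0)=1$ and $c(e)\leq(4e)^e$. This section is devoted to the following theorem.

\begin{thm}\label{hull}
Let $r,e\geq0$ and $b=r\,c(e)$. Let $G$ be strongly $N$-free, with $N\geq3b(b+e)$.

$(1)$ A closed subgroup $K$ of rank $r$ has a closed algebraic extension of rank at most $b$ which is an $(r+e)$-hull of $K$.

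$(2)$ Every $r$-generated subgroup has an $e$-hull of rank at most $b$.
\end{thm}

The case of a cyclic subgroup and its extensions of rank two is known from the work of Louder and Wilton \cite{LW}.

We say that subgroups $E_1,\dots,E_m$ containing $K$ are \emph{free over $K$} if they generate their amalgamated product over $K$. The proof combines two facts. Extensions of a closed subgroup which are not free over it lose rank when they are joined. On the other hand, only boundedly many algebraic extensions can be free over a given subgroup. The relation between amalgams and augmentation ideals used in the first lemma is due to Lewin \cite{Lew}.

\begin{lem}\label{join}
Let $\Phi=\q{E_1,E_2}$ be free, with $E_1,E_2$ finitely generated, and let $K\leq E_1\cap E_2$ be closed in $\Phi$. Then
$$\rk\Phi\leq\rk E_1+\rk E_2-\rk K .$$
If equality holds, then $E_1,E_2$ are free over $K$.
\end{lem}

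\begin{proof}
Put $I=I_{E_1}\cap I_{E_2}$, so that $I_K\subseteq I$. The exact sequence
$$0\to I\to I_{E_1}\oplus I_{E_2}\to I_\Phi\to0$$
splits because $I_\Phi$ is free. Hence $\dim\mathcal D\otimes I=\rk E_1+\rk E_2-\rk\Phi$. By Theorem \ref{jz}(1), the composite $\mathcal D\otimes I_K\to\mathcal D\otimes I\to\mathcal D\otimes I_\Phi$ is injective. So the first map is injective, which gives the inequality.

If equality holds, the first map is onto, and so $\mathcal D\otimes(I/I_K)=0$. Therefore $I/I_K$ has zero image in $\mathcal D\otimes(I_\Phi/I_K)$, and Theorem \ref{jz}(2) gives $I=I_K$. In other words,
$$\mathbb Q[\Phi/K]\to\mathbb Q[\Phi/E_1]\oplus\mathbb Q[\Phi/E_2]$$
is injective. Consider the connected bipartite graph with edge set $\Phi/K$ and vertex set $\Phi/E_1\sqcup\Phi/E_2$. The alternating sum of the edges of a circuit would lie in the kernel, so this graph is a tree. By Bass--Serre theory, $\Phi=E_1*_KE_2$.
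\end{proof}

\begin{lem}\label{few}
Let $K$ be a subgroup of rank $r\geq1$ of a free group $\Phi$ of finite rank. Let $E_1,\dots,E_m\leq\Phi$ be finitely generated and free over $K$. Suppose that $K$ is not a free factor of any $E_i$. Then $m<3r$.
\end{lem}

\begin{proof}
Call two edges of $\G_K$ \emph{$i$-equivalent} if they have the same image in $\G_{E_i}$.

\smallskip\noindent\textbf{Claim 1.} \textit{For each $i$ there is a nonempty union of arcs $\Delta_i\subseteq\G_K$ in which every edge is $i$-equivalent to a different edge of $\Delta_i$.}

Suppose not. Removing arcs one at a time, we can list all the arcs as $\alpha_1,\dots,\alpha_q$ and choose edges $e_l$ of $\alpha_l$ such that $e_l$ is $i$-equivalent to no other edge of $\alpha_l\cup\dots\cup\alpha_q$.

Let $\Psi$ be the free group on the edges of $\G_{E_i}$. Reading loops embeds $E_i$ in $\Psi$. Let $\bar e_l$ and $a_l$ be the elements of $\Psi$ given by the images of $e_l$ and $\alpha_l$. The word $a_l$ contains $\bar e_l^{\pm1}$ exactly once, and contains none of $\bar e_1,\dots,\bar e_{l-1}$. So we may replace $\bar e_q$ by $a_q$ in the basis of $\Psi$, then $\bar e_{q-1}$ by $a_{q-1}$, and so on. Thus $a_1,\dots,a_q$ is part of a basis of $\Psi$.

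The group $\q{a_1,\dots,a_q}$ is the fundamental group of the rose obtained by identifying the marked vertices of $\G_K$, so it has $K$ as a free factor. Hence $K$ is a free factor of $\Psi$, and therefore of the intermediate group $E_i$. This contradiction proves the claim.

\smallskip\noindent\textbf{Claim 2.} \textit{For each nonempty $S\subseteq\{1,\dots,m\}$, some arc lies in $\Delta_i$ for exactly one $i\in S$.}

Otherwise each edge of $\bigcup_{i\in S}\Delta_i$ lies in at least two of these sets. By Claim 1 we can then construct edges $e_0,e_1,\dots$ and indices $i_1,i_2,\dots$ in $S$, with $i_{l+1}\neq i_l$, such that $e_{l-1}$ and $e_l$ are distinct and $i_l$-equivalent.

Fix a lift $\tilde e$ in $T_K$ of every edge $e$ of $\G_K$. There are $h_l\in E_{i_l}\setminus K$ with $h_l\tilde e_{l-1}=\tilde e_l$. As $\G_K$ is finite, $e_u=e_v$ for some $u<v$. Then $h_v\cdots h_{u+1}$ fixes an edge of $T$, so it is trivial. This contradicts the normal form theorem for the amalgam, and proves the claim.

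\smallskip
Start with $S=\{1,\dots,m\}$. Choose an arc as in Claim 2, delete the corresponding index from $S$, and repeat. A chosen arc lies in none of the remaining $\Delta_i$, so the $m$ chosen arcs are distinct. Hence $m\leq3r-1$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{hull}.} The bound on $N$ ensures that all the subgroups formed below are free. We prove $(1)$ by induction on $e$. If $e=0$ or $r=0$, the subgroup $K$ itself will do.

Suppose that $e,r\geq1$. Consider families $E_1,\dots,E_m$ of proper algebraic extensions of $K$, of rank at most $r+e$, which are free over $K$. Any $3r$ members of such a family would generate a free group, so $m<3r$ by Lemma \ref{few}. Take a maximal family, possibly empty, and let $J=\q{K,E_1,\dots,E_m}$. It is algebraic over $K$, and Lemma \ref{join} gives
$$\rk J\leq r+me\leq r(1+3e).$$
Let $K_1$ be a closed algebraic extension of $J$, of rank $r_1\leq r(1+3e)$.

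Let $E\neq K$ be an algebraic extension of $K$ of rank at most $r+e$. If $E$ and $K_1$ were free over $K$, then so would be $E$ and $J$, and we could add $E$ to the family. So the inequality of Lemma \ref{join} is strict, and
$$\rk\q{E,K_1}\leq r_1+e-1 .$$
By Lemma \ref{alg}(2), $\q{E,K_1}$ is algebraic over $K_1$. The induction hypothesis, applied to $K_1$ and $e-1$, gives a closed algebraic extension of $K_1$ which contains all these groups. Its rank is at most $r_1c(e-1)\leq r\,c(e)$. This proves $(1)$.

For $(2)$, let $K_0$ be a closed algebraic extension of the given subgroup $K$, of rank $r_0\leq r$. If $E$ is algebraic over $K$ of rank at most $e$, then $\q{E,K_0}$ is algebraic over $K_0$ of rank at most $r_0+e$. It remains to apply $(1)$ to $K_0$. \qed

\section{Types from the algebraic closure}

For $\bar a\in G^n$ and $\bar a'\in G'^n$, write $\bar a\sim_s\bar a'$ if there are an $s$-hull $L$ of $\q{\bar a}$ in $G$, an $s$-hull $L'$ of $\q{\bar a'}$ in $G'$, and an isomorphism $L\to L'$ sending $\bar a$ to $\bar a'$. The following theorem is a version of Theorem \ref{main} with parameters.

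\begin{thm}\label{types}
For all $k,n$ there are $s=s(k,n)$ and $N=N(k,n)$ with the following property. If $G,G'$ are strongly $N$-free and not $N$-generated, and $\bar a\in G^n$, $\bar a'\in G'^n$ satisfy $\bar a\sim_s\bar a'$, then $\bar a\equiv_k\bar a'$.
\end{thm}

We first need elements which play the role of transcendentals. They are obtained by a big powers argument, in the spirit of Baumslag and Merzlyakov. We write $F(\bar x)$ for a free group with basis $\bar x$.

\begin{lem}\label{generic}
For each $\sigma\geq1$ there is $N$ with the following property. Let $G$ be strongly $N$-free and not $N$-generated, and let $K\leq G$ satisfy $\rk K+d\leq\sigma$. Then there is $\bar x\in G^d$ such that every subgroup $E\geq\q{K,\bar x}$ of rank at most $\sigma$ has the form
$$E=E_0*F(\bar x),\qquad K\leq E_0 .$$
\end{lem}

\begin{proof}
It suffices to treat $d=1$. In general we choose $x_i$ successively for the subgroups $\q{K,x_1,\dots,x_{i-1}}$, and split off $x_d,\dots,x_1$ in turn.

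Put $n=\sigma+1$, and take $N$ large enough for Theorem \ref{hull} with $r=n$ and $e=\sigma$. Start from a closed subgroup containing $K$, of rank at most $\rk K$. Since $G$ is not $N$-generated, we can adjoin an element and pass to a closed subgroup again, by Lemma \ref{closure}(1). This raises the rank by exactly one. Repeating, we reach a closed subgroup $P\geq K$ of rank $n$. Let $t_1,\dots,t_n$ be a basis of $P$. By Lemma \ref{closure}(2), for $h\in G$,
\begin{equation}\label{comm}
[ht_ih^{-1},t_j]=1\quad\Longrightarrow\quad i=j\text{ and }h\in\q{t_i}.
\end{equation}
Indeed $h$ must lie in $P$, where the assertion is clear.

By Theorem \ref{hull}, $P$ has an $(n+\sigma)$-hull $\Phi$ which is free of finite rank. Let $T$ be a Cayley tree of $\Phi$. For a large integer $m$, set
$$g_j=t_1^m\cdots t_j^m,\qquad x=g_n,\qquad u_j=g_{j-1}t_jg_{j-1}^{-1},$$
where $g_0=1$, and let $A_j$ be the axis of $u_j$. Fix a finite generating set of $K$. There is a constant $C$, independent of $m$, such that for all large $m$:

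\begin{itemize}
\item[(a)] the geodesic $[1,x]$ consists of segments $\rho_j\subseteq A_j$ $(1\leq j\leq n)$, each of length at least $m-C$, and of connecting segments of total length at most $C$;
\item[(b)] if $h\in\Phi$ and $hA_i\cap A_j$ has length greater than $C$, then $hu_ih^{-1}$ commutes with $u_j$;
\item[(c)] the generators of $K$, and the translation lengths of the $t_j$, are at most $C$ in length.
\end{itemize}
Here (a) holds because $t_j$ and $t_{j+1}$ do not commute, so the cancellation between their powers is bounded. Property (b) holds because, in a free action on a tree, two elements commute when their axes overlap by more than the sum of their translation lengths. Fix $m$ so large that, in addition,
$$\frac{m-C}{2\sigma C+1}>(n+1)C .$$

Let $E\geq\q{K,x}$ have rank at most $\sigma$. By Lemma \ref{alg}(3), we may assume that $E$ is algebraic over $\q{K,x}$. Then $\q{E,P}$ is algebraic over $P$, of rank at most $n+\sigma$, so $E\leq\Phi$.

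We claim that $\q{u_i}\cap E=1$ for some $i$. Let $\bar E\geq E$ be closed, of rank at most $\sigma$. If every $u_i$ had a nontrivial power in $E$, then every $u_i$ would lie in $\bar E$ by Lemma \ref{closure}(2). By induction on $i$, every $t_i$ would lie in $\bar E$. This is impossible, as $P$ is closed and $\rk P>\sigma$. Fix $i$ as in the claim.

Let $\ell\leq C$ be the translation length of $u_i$. Two distinct vertices of $A_i$ whose distance is divisible by $\ell$ differ by a nontrivial power of $u_i$. Since $\Phi$ acts freely, they lie in different $E$-orbits. So each $E$-orbit of vertices meets $A_i$ in at most $C$ points. The segment $\rho_i$ lies in $T_E$, and $\G_E$ has at most $2\sigma$ marked vertices. Hence $\rho_i$ has a subsegment $\tau$, of length greater than $(n+1)C$, with no interior vertex over a marked vertex. Choose an edge $f$ of $\tau$, and let $\bar f$ be its image in $\G_E$.

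Suppose that $hf\subseteq[1,z]$ with $h,z\in E$. The vertices $1$ and $z$ lie over the base vertex, and the interior vertices of $h\tau$ are unmarked, of valence two in $T_E$. Therefore $h\tau\subseteq[1,z]$. By (c), $z$ cannot be a generator of $K$. If $z=x$, then by (a) the segment $h\tau$ meets some $\rho_j$ in length greater than $C$. By (b) and \eqref{comm}, $j=i$ and $h\in\q{u_i}\cap E=1$.

Thus the loops representing the generators of $K$ avoid $\bar f$, and the loop representing $x$ crosses it exactly once. In particular $\bar f$ does not separate $\G_E$. Let $E_0$ be the fundamental group of its complement. Then $K\leq E_0$ and $E=E_0*\q x$.
\end{proof}

The next proposition is the heart of the argument. The hull of a new element $y$ may interact with arbitrarily distant parts of the closure of $\bar a$. A pigeonhole argument finds a depth at which this interaction pauses, and there the extension is a free product.

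\begin{prop}\label{extension}
For all $n,s'$ there are $s,N$ with the following property. Let $G,G'$ be strongly $N$-free and not $N$-generated. Let $f:L\to L'$ witness $\bar a\sim_s\bar a'$, where $\bar a\in G^n$ and $\bar a'\in G'^n$. Then for each $y\in G$ there is $y'\in G'$ with
$$(\bar a,y)\sim_{s'}(\bar a',y').$$
If $\q{\bar a}\neq1$ and $y\notin L$, there are infinitely many such $y'$.
\end{prop}

\begin{proof}
Set
$$b=(n+1)c(s'),\qquad e=b+s',\qquad s=n\,c(e)^{2b+2}+e .$$
Take $N\geq s$ large enough for Theorem \ref{hull} with both parameters at most $s$, and for Lemma \ref{generic} with $\sigma=s$.

\smallskip\noindent\textit{Step 1. A chain of closures.}
Let $K_0$ be a closed algebraic extension of $\q{\bar a}$ of rank at most $n$. By Theorem \ref{hull}(1), there is a chain
$$K_0\leq K_1\leq\dots\leq K_{2b+2}$$
of closed subgroups of $G$, algebraic over $\q{\bar a}$, such that $K_{j+1}$ is a $(\rk K_j+e)$-hull of $K_j$ and $\rk K_{j+1}\leq c(e)\rk K_j$. Then $\rk K_j+e\leq s$ for all $j$. In particular every $K_j$ lies in $L$.

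Put $K'_j=f(K_j)$. We observe that
\begin{equation}\label{transfer}
K'_{j+1}\text{ is a }(\rk K_j+e)\text{-hull of }K'_j\text{ in }G'.
\end{equation}
Indeed, an algebraic extension of $K'_j$ of rank at most $\rk K_j+e$ is algebraic over $\q{\bar a'}$ and has rank at most $s$. So it lies in $L'$, and its preimage under $f$ lies in $K_{j+1}$.

\smallskip\noindent\textit{Step 2. A free splitting in $G$.}
By Theorem \ref{hull}(2), $\q{\bar a,y}$ has an $s'$-hull $J$ of rank at most $b$. Let $d_j$ be the least length of a tuple $\bar x$ in $G$ with $J\leq\q{K_j,\bar x}$. Then
$$b\geq d_0\geq d_2\geq\dots\geq d_{2b+2}\geq0,$$
so $d_j=d_{j+2}$ for some $j\leq2b$. Call this number $d$, and choose $\bar x\in G^d$ with $J\leq\q{K_j,\bar x}$.

Let $E=\q{K_{j+1},\bar x}$, which is free of rank at most $\rk K_{j+1}+d$. Write $E=E_0*E_1$ with $E_0$ algebraic over $K_{j+1}$. As $d\leq e$, we have $E_0\leq K_{j+2}$. Thus $J\leq\q{K_{j+2},E_1}$, and so $\rk E_1\geq d_{j+2}=d$. Also $\rk E_0\geq\rk K_{j+1}$, because $K_{j+1}$ is closed. Hence $\rk E=\rk K_{j+1}+d$, and the Hopf property gives
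$$E=K_{j+1}*F(\bar x).$$
Since $E$ contains $J$, it is an $s'$-hull of $\q{\bar a,y}$.

\smallskip\noindent\textit{Step 3. A copy in $G'$.}
Choose $\bar x'\in G'^d$ by Lemma \ref{generic}, for the subgroup $K'_j$ and $\sigma=s$. The group $E'=\q{K'_{j+1},\bar x'}$ has rank at most $s$, so $E'=E'_0*F(\bar x')$ with $K'_j\leq E'_0$. As $K'_{j+1}$ is algebraic over $K'_j$, it lies in $E'_0$ by Lemma \ref{alg}(1). Therefore
$$E'=K'_{j+1}*F(\bar x').$$
So there is an isomorphism $g:E\to E'$ which agrees with $f$ on $K_{j+1}$ and sends $\bar x$ to $\bar x'$. Put $y'=g(y)$. Then $\bar a'$ and $y'$ lie in $\q{K'_j,\bar x'}$.

\smallskip\noindent\textit{Step 4. The copy is a hull.}
We show that $E'$ is an $s'$-hull of every finitely generated subgroup $Y\leq\q{K'_j,\bar x'}$. Let $U$ be an algebraic extension of $Y$ in $G'$ of rank at most $s'$. The group $V=\q{U,K'_j,\bar x'}$ satisfies
$$\rk V\leq s'+\rk K_j+d\leq\rk K_j+e\leq s .$$
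By the choice of $\bar x'$ and Lemma \ref{alg}(3), we can write $V=V_1*V_2*F(\bar x')$ with $V_1$ algebraic over $K'_j$. By \eqref{transfer}, $V_1\leq K'_{j+1}$. The free factor $V_1*F(\bar x')$ of $V$ contains $Y$, so it contains $U$. Hence $U\leq E'$, as required.

Taking $Y=\q{\bar a',y'}$, we conclude that $g$ witnesses $(\bar a,y)\sim_{s'}(\bar a',y')$.

\smallskip
For the last assertion, pick $1\neq z\in\q{\bar a'}$. Let $\theta_m$ be the automorphism of $E'$ which fixes $K'_{j+1}$ pointwise and conjugates $\bar x'$ by $z^m$. It preserves $\q{K'_j,\bar x'}$. By Step 4, $\theta_mg$ witnesses $(\bar a,y)\sim_{s'}(\bar a',\theta_my')$. If $y\notin L$, then $y'\notin K'_j$. The normal forms of the elements $\theta_my'$ in $K'_j*F(\bar x')$ then have pairwise distinct initial $K'_j$-syllables, so these elements are distinct.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{types}.} We use induction on $k$, for all $n$ at once. For $k=0$, take $s=N=1$ and apply Lemma \ref{bf}(1). For the inductive step, apply Proposition \ref{extension} to $n$ and $s'=s(k,n+1)$, obtaining $s$ and $N$. Set $s(k+1,n)=s$ and $N(k+1,n)=\max\{N,N(k,n+1)\}$. The hypotheses are symmetric in $G$ and $G'$, so Lemma \ref{bf}(2) applies. \qed

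\bigskip
\noindent\textbf{Proof of Theorem \ref{main}.} The trivial subgroup is an $s$-hull of itself for every $s$. So the empty tuples of any two groups are $\sim_s$-equivalent, and Theorem \ref{types} applies with $N=N(k,0)$. In Proposition \ref{extension}, the numbers $s$ and $N$ are bounded by a fixed number of exponentials of $n+s'$. Iterating $k$ times gives a tower of height $O(k)$. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{char}.} The conditions are sufficient by Theorem \ref{main}. For the converse, note that $F_\omega$ satisfies them and that they are expressed by sentences of finite quantifier rank. The assertions ``$\q{\bar x}$ is free'' and ``$\q{\bar x}\leq\q{\bar y}$'' are quantifier-free. So freeness of all $n$-generated subgroups has quantifier rank $n$, and not being $n$-generated has quantifier rank $n+1$. The maximality condition is the sentence
$$\forall\bar x\,\exists\bar y\,\forall\bar z\ \Big(\q{\bar x}\leq\q{\bar y}\ \wedge\ \big(\q{\bar y}\leq\q{\bar z}\rightarrow\q{\bar z}\leq\q{\bar y}\big)\Big),$$
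which has quantifier rank $3n$. \qed

\bigskip
We also obtain an elimination of quantifiers.

\begin{cor}
For each infinitary formula $\varphi(\bar x)$ of finite quantifier rank there are $N$ and a quantifier-free infinitary formula $\theta$ such that $\varphi(\bar x)$ is equivalent to $\exists\bar y\,\forall\bar z\,\theta(\bar x,\bar y,\bar z)$ in every strongly $N$-free group which is not $N$-generated.
\end{cor}

\begin{proof}
Let $\varphi$ have quantifier rank at most $k$ and $n$ free variables, and put $s=s(k,n)$. For $N$ large, every $n$-tuple has an $s$-hull generated by $n\,c(s)$ elements, by Theorem \ref{hull}. The statement that $\q{\bar y}$ is an $s$-hull of $\q{\bar x}$ is universal, with $s$ quantified variables. When it holds, Theorem \ref{types} shows that the truth of $\varphi(\bar x)$ depends only on the marked group $\q{\bar x,\bar y}$. This is a quantifier-free condition.
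\end{proof}

\section{Negative curvature \& Galois groups}

To verify strong $N$-freeness we use the following known results.

\begin{thm}\label{known}
$(1)$ \emph{\cite{KW}} For each $n$ there is $\kappa(n)$ with the following property. Consider an $n$-tuple of isometries of a geodesic $\delta$-hyperbolic space, with $\delta>0$. Either it freely generates a group whose orbit maps are quasi-isometric embeddings, or it is Nielsen equivalent to a tuple whose first entry moves some point by less than $\kappa(n)\delta$.

$(2)$ \emph{\cite[Theorem 1.1]{KL}} In a hyperbolic group, every ascending chain of free quasiconvex subgroups of constant rank stabilizes.

$(3)$ \emph{\cite{LW,Lin}} If $3\leq\pi(w)<\infty$, then $F_n/\langle\!\langle w\rangle\!\rangle$ is hyperbolic, its finitely generated subgroups are quasiconvex, and its subgroups of rank less than $\pi(w)$ are free. \qed
\end{thm}

\noindent\textbf{Proof of Theorem \ref{geom}.} Let $N$ be given by Theorem \ref{main}. Suppose that $G$ is a nonfree hyperbolic group whose $N$-generated subgroups are free and quasiconvex. An infinite strictly ascending chain of $N$-generated subgroups would have a subchain of constant rank, contrary to Theorem \ref{known}(2). So $G$ is strongly $N$-free. It is not $N$-generated, since it is not free. Thus Theorem \ref{main} applies to $G$ and $F_\omega$. The first-order statement follows because $F_\omega\equiv F_2$ \cite{Sel,KM}.

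It remains to check that the listed groups are of this kind. In case $(3)$, take $R\geq\max_{n\leq N}\kappa(n)$. Apply Theorem \ref{known}(1) to a generating tuple of least length of a nontrivial $N$-generated subgroup. No Nielsen equivalent tuple has a trivial entry, so the second alternative is excluded. The subgroup is therefore free and quasi-isometrically embedded, hence quasiconvex.

Case $(1)$ follows from case $(3)$ after enlarging $R$. The universal cover is CAT$(-1)$, so it is $\delta$-hyperbolic for a universal $\delta$. Every nontrivial deck transformation moves every point by at least twice the injectivity radius. The group is not free, because its cohomological dimension is at least two.

In case $(2)$, take $R\geq\max\{3,N+1\}$ and use Theorem \ref{known}(3). The group is not free, because $w$ is neither trivial nor primitive. \qed

\bigskip
\noindent\textbf{Proof of Theorem \ref{galois}.} Let $s,N$ be given by Proposition \ref{extension} for $n$ and $s'=s(k,n+1)$. Enlarge $N$ so that $N\geq N(k,n+1)$, and put $b=\max\{N,n\,c(s)\}$. Let $\bar a$ be an $n$-tuple generating $A$. Every parameter from $A$ is a word in $\bar a$, so we may use $\bar a$ as parameters without changing the quantifier rank.

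We first construct an $Aut(F/A)$-invariant subgroup $L$, of rank at most $b$, which contains the finite sets in question. If $\rk F\leq N$, take $L=F$. Otherwise, let $L_0$ be generated by the algebraic extensions of $A$ of rank at most $s$. There are finitely many of them \cite{Tak}, and $L_0$ is invariant. By Theorem \ref{hull}, $L_0$ lies in a subgroup of rank at most $n\,c(s)$. Let $L$ be the greatest among the subgroups of least rank containing $L_0$, which exists by Theorem \ref{jz}(3). It is an invariant $s$-hull of $A$, of rank at most $b$.

Let $y\notin L$. Apply Proposition \ref{extension} to the identity of $L$, and then Theorem \ref{types}. We get infinitely many $y'\in F$ with $(\bar a,y)\equiv_k(\bar a,y')$. So $y$ belongs to no finite set defined over $A$ by a formula of quantifier rank at most $k$.

Now put $H=L\cap acl(A)$. It is invariant and contains all the finite sets in question. By \cite[Section 3]{OV}, $acl(A)$ is finitely generated and compressed. Hence $\rk H\leq\rk L\leq b$ by Theorem \ref{jz}(1).

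The orbits of $Aut(F/A)$ on $H$ are finite and $H$ is finitely generated, so the action factors through a finite subgroup of $Aut(H)$. Such a subgroup acts faithfully on $H_1(H;\mathbb Z)$, because the kernel of that action is torsion-free. By Minkowski's lemma it also acts faithfully on $H_1(H;\mathbb Z/3)$. Its order is therefore at most $3^{b^2}$. \qed

\bigskip
The hypothesis of large rank enters only through Lemma \ref{generic}, and our method leaves the following question open. Is $F_n$ an elementary subgroup of $F_{n+1}$, for every $n\geq2$, when the relation $y\in\q{x_1,\dots,x_{n-1}}$ is added to the language? With $n$ generators in place of $n-1$, the answer is clearly negative.

\begin{thebibliography}{MVW07}

\bibitem[JZ24]{JZ} A.~Jaikin-Zapirain. Free groups are $L^2$-subgroup rigid. arXiv:2403.09515.

\bibitem[KL24]{KL} J.~Kohav and N.~Lazarovich. Ascending chains of free quasiconvex subgroups. arXiv:2405.13534.

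\bibitem[KM06]{KM} O.~Kharlampovich and A.~Myasnikov. Elementary theory of free non-abelian groups. \emph{J. Algebra}, 302:451--552, 2006.

\bibitem[KS21]{KS} O.~Kharlampovich and R.~Sklinos. First-order sentences in random groups. Preprint, 2021.

\bibitem[KW03]{KW} I.~Kapovich and R.~Weidmann. Nielsen methods and groups acting on hyperbolic spaces. \emph{Geom. Dedicata}, 98:95--121, 2003.

\bibitem[Lew70]{Lew} J.~Lewin. On the intersection of augmentation ideals. \emph{J. Algebra}, 16:519--522, 1970.

\bibitem[Lin25]{Lin} M.~Linton. The geometry of subgroups of mapping tori of free groups. arXiv:2510.03145.

\bibitem[LW22]{LW} L.~Louder and H.~Wilton. Negative immersions for one-relator groups. \emph{Duke Math. J.}, 171:547--594, 2022.

\bibitem[MVW07]{MVW} A.~Miasnikov, E.~Ventura, and P.~Weil. Algebraic extensions in free groups. In \emph{Geometric group theory}, Trends Math., pages 225--253. Birkh\"auser, 2007.

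\bibitem[OV16]{OV} A.~Ould Houcine and D.~Vallino. Algebraic and definable closure in free groups. \emph{Ann. Inst. Fourier}, 66:2525--2563, 2016.

\bibitem[Pud14]{Pud} D.~Puder. Primitive words, free factors and measure preservation. \emph{Israel J. Math.}, 201:25--73, 2014.

\bibitem[Sel06]{Sel} Z.~Sela. Diophantine geometry over groups VI: the elementary theory of a free group. \emph{Geom. Funct. Anal.}, 16:707--730, 2006.

\bibitem[SS88]{SS} S.~Shelah and J.~Spencer. Zero-one laws for sparse random graphs. \emph{J. Amer. Math. Soc.}, 1:97--115, 1988.

\bibitem[Tak51]{Tak} M.~Takahasi. Note on chain conditions in free groups. \emph{Osaka Math. J.}, 3:221--225, 1951.

\end{thebibliography}
\end{document}
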